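# The quasi-isometric classification of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all right-angled Artin groups up to quasi-isometry. From a finite graph we compute a finite weighted graph, its core. Two right-angled Artin groups are quasi-isometric if and only if their cores agree up to rescaling. In particular, their quasi-isometry problem is decidable. We also prove the conjecture of Casals-Ruiz on embeddings between quasi-isometric right-angled Artin groups, and answer a commensurability question of Huang.

## 1. Introduction

Let $A_\Gamma$ be the right-angled Artin group of a finite nonempty simplicial graph $\Gamma$. When are $A_\Gamma$ and $A_\Delta$ quasi-isometric? The previous answers cover special classes.

- Free products reduce to their factors (Papasoglu–Whyte [PW]).
- Trees and $n$-trees were classified by Behrstock–Neumann [BN] and Behrstock–Januszkiewicz–Neumann [BJN].
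- Atomic graphs were classified by Bestvina–Kleiner–Sageev [BKS]. Huang extended this to groups with finite outer automorphism group [H1], and to weak type I and type II [H2].
- Margolis [M] classified a large family of groups that split over $\mathbb Z$, using JSJ trees and stretch factors.

Further invariants appear in [O, AGM]. The general problem remained open; see [BBP] for a recent account. Casals-Ruiz [C] conjectured a general necessary condition and verified it for the classes then understood.

We identify vertex sets with induced subgraphs. Write $\partial C$ for the set of vertices outside $C$ with a neighbour in $C$, and $L^\perp$ for the set of vertices adjacent to all of $L$. The following definitions apply to any graph.

- A *branch at $u$* is a component $C$ of the complement of the closed star of $u$. Its boundary $L=\partial C$ is a *separator*, and $C$ is a branch *over* $L$.
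- A separator $L$ is *free* if $L^\perp$ meets at least two components of the complement of $L$. The graph is *saturated* if every free separator is the link of a vertex.
- A separator $L$, and each branch over it, is *thin* if $L^\perp$ is a clique.

A *weighted graph* is a finite graph with a positive integer $m(C)$ for each thin branch $C$. A *core* of $\Gamma$ is built in two steps.

1. **Saturate.** While some free separator is not a link, add a vertex with that link. Then give every thin branch weight 1.
2. **Fold.** While two distinct branches at one vertex are equivalent, delete one. If they are thin, add its weight to that of the other.

Equivalence is defined in §3 and decided by a finite recursion in §7. Folding is made precise in §5.

**Theorem A.** *A core of $\Gamma$ can be computed from $\Gamma$. Let $(\Gamma_0,m)$ and $(\Delta_0,m')$ be cores of $\Gamma$ and $\Delta$. Then $A_\Gamma$ and $A_\Delta$ are quasi-isometric if and only if there are a graph isomorphism $\alpha:\Gamma_0\to\Delta_0$ and positive reals $(\lambda_u)_{u\in\Gamma_0}$ such that*
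$$m'(\alpha C)=m(C)\prod_{u\in(\partial C)^\perp}\lambda_u\qquad\text{for every thin branch }C.\tag{$*$}$$
*In particular, quasi-isometry of right-angled Artin groups is decidable.*

Geometrically, copies of a thin branch $C$ are attached with density $m(C)$ to the flat spanned by $(\partial C)^\perp$. Equation $(*)$ says that rescaling the axes matches these densities.

Let $\Gamma^e$ be the extension graph of Kim–Koberda [KK].

**Theorem B** (Conjecture 1 of [C]). *If $A_\Gamma$ and $A_\Delta$ are quasi-isometric, then $\Gamma$ is an induced subgraph of $\Delta^e$ and $\Delta$ is an induced subgraph of $\Gamma^e$. In particular, each group embeds in the other.*

A connected graph has *weak type II* if $\operatorname{lk}v\cap\operatorname{lk}w$ does not separate it whenever $d(v,w)=2$. Huang [H2, §1.2] asked whether quasi-isometry implies commensurability for these groups.

**Theorem C.** *There are right-angled Artin groups of weak type II that are quasi-isometric but not commensurable.*

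The one deep result we quote is Huang's theorem on stable subgraphs (§4). Folding generalises the bisimilarity of [BN]. The weights generalise the branch counts of [H2] and the stretch factors of [M].

## 2. Extension graphs

The vertices of $E=\Gamma^e$ are the conjugates of the generators, and two are adjacent when they commute. For a vertex $v$ we write $gv$ for $gvg^{-1}$. We use $\operatorname{st},\operatorname{lk}$ in $\Gamma$ and $\operatorname{St},\operatorname{Lk}$ in $E$.

For $M\subseteq\Gamma$, the vertices of $E$ lying in $A_M$ form $M^e$. A set $P=gM^e$ is *parabolic*, and $gA_M$ is a *coset of $P$*. We use these standard facts [S, AM, KK].

- Intersections of parabolic sets are parabolic, and strict chains of them have length at most $|\Gamma|$.
- A parabolic subset of $M^e$ is an $A_M$-translate of some $N^e$ with $N\subseteq M$.
- $(M^e)^\perp=(M^\perp)^e$, and the stabiliser of $M^e$ is $A_M\times A_{M^\perp}$.
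- Every clique of $E$ lies in a translate of $\Gamma$.

Label the Cayley graph edge $(x,xs)$ by $xsx^{-1}\in E$. The *height* $h_u(x)$ is the signed number of edges labelled $u$ on a path from $1$ to $x$. These edges are dual to the hyperplanes crossing one standard line, so
$$d(x,y)=\sum_u|h_u(x)-h_u(y)|,\qquad h_u(ux)=h_u(x)+1.$$
If $u\notin P$, then $h_u$ is constant on each coset of $P$. The set $X_v=\{x:v\in x\Gamma\}$ is the coset of $\operatorname{St}v$, so for $v\notin\operatorname{St}u$ we may put $h_u(v)=h_u(X_v)$. This function is constant on each branch $B$ at $u$, so the branches $u^kB$ are distinct. Also:

**(H)** If $P$ is parabolic and $u\notin P$, then $h_u$ is constant on $P\setminus\operatorname{St}u$, equal to its value on any coset of $P$.

A component of the complement of $L$ is *full* over $L$ if its boundary is $L$. A full component $Z$ is a branch at every vertex of $L^\perp\setminus Z$. Thus $L$ is a separator exactly when $L^\perp\neq\emptyset$ and there are at least two full components.

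For connected nonempty $C\subseteq\Gamma$, let $\tilde C$ be the component of $E\setminus(\partial C)^e$ containing $C$.

**Lemma 2.1.**

(a) $\partial\tilde C=(\partial C)^e$, and $\tilde C$ misses $(\Gamma\setminus C)^e$.

(b) Each component of $E\setminus M^e$ has the form $ag\tilde C$ with $\partial C\subseteq M$, $a\in A_M$ and $g\in A_{(\partial C)^\perp}$. Moreover, either $g=1$ and $C\cap M=\emptyset$, or $(\partial C)^\perp\not\subseteq M$.

(c) The full components over $L^e$ are the sets $g\tilde C$, with $C$ full over $L$ and $g\in A_{L^\perp}$. They correspond bijectively to the pairs $(C,gA_{C\cap L^\perp})$, and $g\tilde C\cap(L^\perp)^e=g(C\cap L^\perp)^e$.

(d) If two distinct full components over a separator of $E$ both meet $\Gamma$, they have the form $\tilde C,\tilde C'$ with $\partial C=\partial C'$.

*Proof.* (a) Put $L=\partial C$. Each generator in $C\cup L$ fixes a vertex of $C$. So $A_{C\cup L}C$ is connected, misses $L^e$, and is adjacent to every vertex of $L^e$. This gives the boundary.

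Write $A_\Gamma$ as the amalgam over $A_L$ of the groups $A_{D\cup L}$, where $D$ runs over the components of $\Gamma\setminus L$. The Bass–Serre tree has vertices $gA_L$ and $gA_{D\cup L}$. Adjacent vertices of $E$ have intersecting fixed subtrees. A vertex outside $L^e$ fixes none of the vertices $gA_L$ with $g\in A_{L^\perp}$. So the fixed subtrees from one component of $E\setminus L^e$ are not separated by these vertices. Taking $g=1$ proves (a).

(b) Let $Z$ be a component. Choose $g$ nearest to $A_M$ such that $g\Gamma$ meets $Z$. Translate by $A_M$ so that the gate of $g$ in $A_M$ is $1$.

Suppose $v\in\Gamma$ and $gv\in M^e$. The convex set $X_{gv}$ contains $g$ and meets $A_M$, so it contains $1$. Hence $gv=v\in M$. Since $g$ is shortest in $A_Mg$, we get $g\in A_{\operatorname{lk}v}$.

Let $gC$ be a component of $g\Gamma\cap Z$. By the preceding paragraph, $\partial C\subseteq M$ and $g\in A_{(\partial C)^\perp}$, so $Z\subseteq g\tilde C$. It remains to show that $g\tilde C$ misses $M^e$. For $g=1$ this is (a). Otherwise the first letter of a reduced word for $g$ is outside $M$. The last letter $s^{\pm1}$ has $s\notin C$, by minimality. So $g\tilde C$ is a branch at the vertex $gs\notin M^e$, of height $h_{gs}(g)\ne0$. Apply (H).

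(c) The list follows from (a) and (b). In the tree above, the vertices $gA_L$ and $gA_{D\cup L}$ with $g\in A_{L^\perp}$ span a subtree. So the former separate the latter from each other, which gives the bijection. The last formula follows because the sets $g(C\cap L^\perp)$ cover $(L^\perp)^e$.

(d) Let $P$ be the separator and $M=P\cap\Gamma$. Choose components $C,C'$ of $\Gamma\setminus M$ in the two given components. By (a), $\tilde C$ and $\tilde C'$ are distinct components of $E\setminus M^e$, and they contain the given ones. A vertex of $P\setminus M^e$ would join them. So $P=M^e$. ∎

Hence the separators of $E$ are the translates of the sets $L^e$ with $L$ a separator of $\Gamma$. Freeness, thinness and saturation agree in $\Gamma$ and $E$. The branches at $u\in\Gamma$ that meet $\Gamma$ are the $\tilde C$ with $C$ a branch at $u$.

Full components over a separator $L$ of $E$ are *parallel* if they lie in one $\langle L^\perp\rangle$-orbit. A full component $Z$ is a *factor component* if it meets $L^\perp$, and a *point component* otherwise. A point component has a *position* $p(Z)=(h_u(Z))_{u\in L^\perp}$. By (c), positions identify each parallel family of point components with a coset of $L^\perp$.

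Over a thin separator, the branches are exactly the point components. A singleton branch $\{t\}$ is never thin. Nor does $t$ lie in $L^\perp$ for a thin $L$, since $\operatorname{Lk}t\subseteq\operatorname{Lk}u$ for some $u\notin\operatorname{St}t$.

We often use the following observation.

**(Locality)** Let $L$ be a separator and $x\in L$. The restriction of a graph isomorphism to $\operatorname{St}x$ determines its restriction to $L^\perp$, the image of $L$, and the image of every full component over $L$.

Indeed, $L^\perp\subseteq\operatorname{St}x$, every full component meets $\operatorname{St}x$, and a branch at $u$ is determined by $u$ and one of its vertices.

**Lemma 2.2.** (a) There is no infinite sequence of branches $B_i$ of $E$ with a common vertex, together with vertices $x_i\in B_i$ such that $x_i\notin B_j$ for all $j>i$.

(b) Two given vertices lie in distinct full components over only finitely many separators.

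*Proof.* Given a sequence of separators $L_i$, choose a parabolic set $P$ maximal among those contained in infinitely many terms, and pass to those terms. By maximality, a vertex outside $P$ lies in only finitely many $L_i$. So a finite path avoiding $P$ avoids almost all $L_i$.

For (a), take $L_i=\partial B_i$. A path in $B_1$ from the common vertex to $x_1$ gives a contradiction. For (b), given infinitely many such separators, choose $x\in L_i\setminus P$ for some $i$. Join the two vertices by a path meeting $L_i$ only in $x$. It avoids $P$ but must meet every $L_j$. ∎

**Lemma 2.3.** Saturation terminates. The resulting graph $\hat\Gamma$ has $A_{\hat\Gamma}$ quasi-isometric to $A_\Gamma$, and $\hat\Gamma^e$ is an induced subgraph of $\Gamma^e$.

*Proof.* Consider one step $\Gamma'=\Gamma\cup\{t\}$ with $\operatorname{lk}t=L$. Choose $v_1,v_2\in L^\perp$ in distinct components of $\Gamma\setminus L$, so $L=\operatorname{lk}v_1\cap\operatorname{lk}v_2$.

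Let $L'$ be a free separator of $\Gamma'$ that is not a link. If $t\in L'^\perp$, then $L'\subsetneq L$, so $t$ and $v_1$ lie in one component of $\Gamma'\setminus L'$. Thus $L'$ separates two vertices $a,b\in L'^\perp\cap\Gamma$, and $L''=L'\setminus\{t\}$ is free in $\Gamma$. Moreover,
$$t\in L'\iff a,b\in L\iff v_1,v_2\in L''.$$
So $L''$ determines $L'$, differs from $L$, and is not a link in $\Gamma$. The number of free separators that are not links therefore decreases.

Write $\Gamma=\Gamma_1\cup_L\Gamma_2$ with $v_i\in\Gamma_i$. Map $v_1,v_2$ to $1\in\mathbb Z/3$ and the other generators to $0$. By Bass–Serre theory, the kernel in $A_\Gamma$ is the amalgam over $A_L$ of $H_1$, $H_2$ and $A_L\times F_2$. Here $H_i$ is the group of three copies of $\Gamma_i$ glued along $\operatorname{st}v_i$. The kernel in $A_{\Gamma'}$ is the same with $F_5$ in place of $F_2$.

These are graph products over one graph, differing in one vertex group. A bilipschitz bijection $F_2\to F_5$ fixing $1$ exists by [W]. Applying it to the syllables of normal forms gives a bilipschitz bijection of the kernels (compare [JS]).

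Finally, $t\mapsto v_2v_1v_2^{-1}$ embeds $\Gamma'$ in $\Gamma^e$ as an induced subgraph. By [KK], high powers of its vertices generate a copy of $A_{\Gamma'}$. This embeds $\Gamma'^e$ in $\Gamma^e$. ∎

## 3. Weighted isomorphisms

Let $\Gamma$ be weighted. Each parallel family of thin branches of $E$ is a translate of the family of a unique $\tilde C$; give it weight $m(C)$. If $U$ is a union of parallel families over one separator, let $m(U)$ be the sum of their weights.

A *scaled isomorphism* is an isomorphism $\phi$ of extension graphs together with a positive function $\lambda_\phi$ on vertices. Scales multiply under composition, and elements of $A_\Gamma$ have scale 1. When we say that maps *agree*, or that a map is *trivial*, on a set, this includes the scales. Put $\lambda_\phi(K)=\prod_{u\in K}\lambda_\phi(u)$.

Consider a groupoid $\mathcal H$ of scaled isomorphisms whose objects are weighted graphs, and which contains $A_\Gamma$ for each object $\Gamma$. Two full components over a separator $L$ are *$\mathcal H$-equivalent* if an element of $\mathcal H$ trivial on $L$ takes one to the other. The classes are unions of parallel families. Call $\mathcal H$ *balanced* if
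$$m(\phi U)=\lambda_\phi(L^\perp)\,m(U)\tag{1}$$
for every $\phi\in\mathcal H$ and every class $U$ of branches over a thin separator $L$.

**Lemma 3.1.** There is a largest balanced groupoid $\mathcal W$. A scaled isomorphism $\phi:\Gamma^e\to\Delta^e$ lies in $\mathcal W$ if any of the following holds.

(a) It maps $\mathcal W$-classes of thin branches onto $\mathcal W$-classes, satisfying (1).

(b) On each finite set it agrees with an element of $\mathcal W$.

(c) For some $S\subsetneq\Gamma^e$ and each component $Z$ of $\Gamma^e\setminus S$, it agrees on $Z\cup S$ with some $\phi_Z\in\mathcal W$.

(d) The preimages $U$ of the $\mathcal W$-classes of thin branches form an $A_\Gamma$-invariant partition into unions of parallel families, and satisfy (1).

*Proof.* Each $A_\Gamma$ is balanced. Let $\mathcal W$ be generated by all balanced groupoids. Its elements map its classes to its classes, by conjugation. These classes are unions of classes of each generating groupoid. So (1) holds for generators by summation, and then for products.

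(a) These maps form a groupoid containing $\mathcal W$. Its classes are unions of $\mathcal W$-classes, so it is balanced.

(b) Each instance of condition (a) involves only finitely many vertices.

(c) We check (a) at a thin $L$. If $L\not\subseteq S$, use Locality. If $L\subseteq S$, all the $\phi_Z$ agree on $L$, so they act identically on the classes over $L$. Each branch has the same image under $\phi$ as under some $\phi_Z$, and the clique $L^\perp$ lies in one $Z\cup S$.

(d) Regard source and target as distinct objects. By (a), $\phi A_\Gamma\phi^{-1}\subseteq\mathcal W$. So $\phi$ and the $\mathcal W$-automorphisms of $\Delta^e$ generate a balanced groupoid. ∎

Elements of $\mathcal W$ are called *weighted isomorphisms*. From now on, *equivalent* means $\mathcal W$-equivalent. Branches $C,C'$ of $\Gamma$ are equivalent if $\tilde C,\tilde C'$ are. The lemma has three immediate consequences.

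- Distinct equivalent branches can be *swapped* by a weighted automorphism trivial elsewhere, by (c).
- Two singleton branches over one separator can be swapped with scale 1, by (a).
- An isomorphism of finite graphs satisfying $(*)$ extends equivariantly to a weighted isomorphism, by (d).

## 4. Quasi-isometries give weighted isomorphisms

A subgraph $M\subseteq\Gamma$ is *stable* if every quasi-isometry from $A_\Gamma$ to a right-angled Artin group takes each coset of $A_M$ within bounded Hausdorff distance of a standard coset. The bound may depend only on the graphs and the quasi-isometry constants.

**Theorem** (Huang [H1]; also used in this form in [AGM]). *For each vertex $v$, either $\operatorname{st}v$ or $\operatorname{lk}v$ is stable. Intersections of stable subgraphs are stable.*

**Proposition 4.1.** Let $\Gamma,\Delta$ be saturated, with all weights 1. If there is a quasi-isometry $q:A_\Gamma\to A_\Delta$, then there is a weighted isomorphism $\Gamma^e\to\Delta^e$.

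*Proof.* **Step 1: stable sets.** Call $gM^e$ stable if $M$ is. For $v\in E$ put
$$P_v=\{w:\operatorname{Lk}v\subseteq\operatorname{St}w\}.$$
This is the least stable set containing $v$. To see this, let $v\in\Gamma$. Intersecting a stable star or link for each neighbour of $v$ gives a stable set containing $v$ and contained in $P_v$. Conversely, suppose $v\in M$ and $w\in(P_v\cap\Gamma)\setminus M$. The transvection taking $v$ to its product with $w$ sends $A_M$ to a subgroup commensurable with no parabolic subgroup, as the abelianisation shows. So $M$ is not stable.

The map $q$ induces a bijection $q_*$ of stable sets. It preserves inclusions and intersections, which correspond to coarse inclusions and intersections of cosets [H1]. It also preserves cliques and their sizes, by growth.

It preserves elementwise commutation too. The cosets of $P$ have as union a coset of $P\cup P^\perp$, which $q$ therefore coarsely preserves. And $P,P'$ commute exactly when $P\subseteq P'\cup P'^\perp$, $P'\subseteq P\cup P^\perp$ and $P\cap P'$ is a clique. Finally, the definition shows that distinct $v,w$ are adjacent exactly when $P_v,P_w$ commute.

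**Step 2: an isomorphism.** Call $v,w$ *twins* if $P_v=P_w$. We show that $P'=q_*P_v$ equals some $P_{v'}$, and that $v$ and $v'$ have equally many twins.

If $P_v$ is a clique, the twins of $v$ are the vertices of $P_v$ outside all its proper stable subsets. By inclusion–exclusion, $P'$ has equally many such vertices. This proves the claim.

Otherwise some $x\notin\operatorname{St}v$ lies in $P_v$. Then $v$ has infinitely many twins, such as the vertices $x^kv$. All twins have link $L=\operatorname{Lk}v$, which is the set of vertices commuting with $P_v$. Let $L'$ be the set of vertices commuting with $P'$. Then $Q'=P'\setminus L'$ lies in $L'^\perp$ and has at least two vertices. Write $P(w)=q_*^{-1}P_w$. If $w\notin L'$, then $P(w)\not\subseteq L$.

Suppose $Q'$ lies in one component $Z'$ of $\Delta^e\setminus L'$. For adjacent $w_1,w_2\in Z'$, the nonempty sets $P(w_i)\setminus L$ commute, so their union is connected. Hence all sets $P(w)\setminus L$ with $w\in Z'$ lie in one component $Z$ of $E\setminus L$.

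Choose a twin $t\notin Z$ of $v$. By (H), $h_t$ equals $h_t(Z)$ on every coset of every such $P(w)$. A coset of $P'$ is covered by cosets of the $P_w$ with $w\in Q'$. So $h_t$ is bounded on a coset of $P_v$, contradicting $t\in P_v$.

Thus $L'$ is a free separator. By saturation, $L'=\operatorname{Lk}v'$ for some $v'$, and $P'\subseteq P_{v'}$. For $x\in L$ we have $q_*P_x\subseteq L'$. So $P(v')$ commutes with $L$, which means $P(v')\subseteq P_v$. Hence $P'=P_{v'}$, and both twin classes are countably infinite.

Applying this also to $q^{-1}$ and matching twins, we obtain a graph isomorphism $\phi$ with $P_{\phi v}=q_*P_v$.

**Step 3: densities.** For a clique $K$ define
$$f_K:\langle K\rangle=\mathbb Z^K\to\mathbb Z^{\phi K},\qquad f_K(z)=(h_w(qz))_{w\in\phi K}.$$
Let $c,c'\subseteq K$ be twin classes with $c\not\subseteq P_{c'}$. By stability, changing the $c'$-coordinates of $z$ changes the $\phi c$-coordinates of $f_K(z)$ by a bounded amount. Apply this to $q$ on a clique $P_c$ and to $q^{-1}$ on $P_{\phi c}$. It follows that $f_c$ is a quasi-isometry for every finite twin class $c$.

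Let $I_R$ denote the lattice cube of radius $R$ in the relevant dimension. Fix a nonprincipal ultrafilter $\omega$ and put
$$\mu_c=\lim_{R\to\omega}|f_c^{-1}(I_R)|/|I_R|\in(0,\infty).$$

Let $L\subseteq\Gamma$ be thin and $K=L^\perp$. Then $K$ is a union of finite twin classes. Order them $c_1,\dots,c_n$ so that $c_j\not\subseteq P_{c_i}$ for $j>i$. The $j$th block of $f_K(z)$ is
$$f_{c_j}(z_j)+O\Big(1+\sum_{i>j}|z_i|\Big).$$
Let $f$ be at bounded distance from $f_K$, and let $I=\prod_j I_{R_j}$. Downward induction on $j$ gives
$$\prod_j f_{c_j}^{-1}(I_{R_j-r_j})\subseteq f^{-1}(I)\subseteq\prod_j f_{c_j}^{-1}(I_{R_j+r_j}),$$
with $r_j$ independent of $R_1,\dots,R_j$. Take ultralimits in the order $R_1,R_2,\dots,R_n$. Since the $f_c$ have bounded fibres, $|f^{-1}(I)|/|I|$ tends to $\prod_j\mu_{c_j}$.

Let $C$ be a branch over $L$ and $y\in C$. Then $P_y$ misses $K$, since $y$ has a neighbour in $C$. For $z\in\mathbb Z^K$, the point $qz$ is uniformly near a coset of $P_{\phi(zy)}$. By (H), the map $z\mapsto p(\phi(z\tilde C))$ is at bounded distance from $f_K$. Counting branches with position in $I$ now gives
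$$m(\phi U)=m(U)\prod_{c\subseteq K}\mu_c\tag{2}$$
whenever $U$ and $\phi U$ are both unions of parallel families. The same argument applies over translates of $L^e$.

Consider all pairs $(\phi,\lambda)$ such that $\phi$ arises from a quasi-isometry as in Step 2, and (1) holds for the set of all branches over each thin separator. These form a groupoid containing the groups $A_\Gamma$, and by (2) it is balanced. Our $\phi$ belongs to it if we put $\lambda=\mu_c^{1/|c|}$ on each finite twin class $c$, and $\lambda=1$ elsewhere. ∎

## 5. Cores

Let $C_1\ne C_2$ be branches at $u\in\Gamma$ over the same separator $L$. Put
$$R=\Gamma\setminus(C_1\cup C_2),\qquad \Gamma_i=R\cup C_i,\qquad E_i=\Gamma_i^e.$$
Call the pair *regular* if the following two finite conditions hold.

- For each thin separator $M_i$ of $\Gamma_i$, $i=1,2$, there is a thin separator $M$ of $\Gamma$ with $M^\perp=M_i^\perp$ (each computed in its own graph) such that $D\mapsto D\cap\Gamma_i$ is a bijection from the branches over $M$, omitting $C_{3-i}$, to the branches over $M_i$.
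- Every thin separator of $\Gamma$ arises in this way for some $i$.

In that case we weight $\Gamma_i$ by $m(D\cap\Gamma_i)=m(D)$, except that $C_i$, if thin, gets weight $m(C_1)+m(C_2)$. If $C_1$ and $C_2$ are equivalent, the passage from $\Gamma$ to $\Gamma_1$ is a *fold*.

**Proposition 5.1.** If $C_1$ and $C_2$ are equivalent, the pair is regular. There is a weighted isomorphism $\Theta:E_1\to E$ that is trivial on $\Gamma_1$, and on $\operatorname{St}v$ whenever $\operatorname{st}v\subseteq\Gamma_1$.

*Proof.* **Step 1.** Each component $Z$ of $E\setminus E_1$ is a branch equivalent to infinitely many branches that meet $E_1$.

Write $Z=ag\tilde D$ as in Lemma 2.1(b). Either $D=C_2$ or $C_2$ meets $(\partial D)^\perp$. In both cases $\partial D\subseteq L$, so $Z$ is a branch at $au$. If $D=C_2$, use the branches $au^k\tilde C_1$.

Otherwise $D$ meets $\Gamma_1$. It suffices to find $s\in\Gamma_1\cap(\partial D)^\perp\setminus D$ and use the branches $as^k\tilde D$. If $u\notin D$, take $s=u$. If $u\in D$, then $g\tilde D\neq\tilde D$, so there is some $s\in(\partial D)^\perp\setminus D$. Suppose $s\in C_2$. Then $D$ misses $C_2\cup L$, so $\partial D=L$. By equivalence and Lemma 2.1(c), $C_1$ also meets $L^\perp$, and we choose $s$ there instead.

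**Step 2.** Given a finite set $S$ with $\Gamma_1\subseteq S\subseteq E_1$ and a vertex $w\in E$, some product of swaps trivial on $S$ moves $w$ into $E_1$.

While the image of $w$ lies in a component $Z$ of $E\setminus E_1$, swap $Z$ with a branch $Z^*$ that meets $E_1$ and misses $S$. Then add a vertex of $Z^*\cap E_1$ to $S$. If this continued forever, pulling these branches and vertices back by the accumulated swaps would contradict Lemma 2.2(a).

If $\operatorname{st}v\subseteq\Gamma_1$, each swap preserves $\operatorname{St}v$, which misses $Z$. So it also misses $Z^*$, and the swap is trivial on it.

**Step 3.** By Step 2, a back-and-forth construction gives a scaled isomorphism $\Theta:E_1\to E$ that agrees on each finite set with a weighted automorphism of $E$. It is trivial on the required sets. There is a similar map from $E_2$.

Let $M_1$ be thin in $\Gamma_1$. Then $\Theta M_1^e$ bounds a branch that meets $\Gamma$ and is at a vertex of $\Gamma$. So it equals $M^e$ for a thin $M$ with $M^\perp=M_1^\perp$. The branches over $M$ that meet $\Gamma_1$ correspond to the branches over $M_1$.

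No branch $D$ over $M$ is a proper subset of $C_2$. Otherwise $M$ would meet $C_2$ and lie in $C_2\cup L$, so $M^e\setminus L^e$ would be a nonempty subset of $\tilde C_2$. But the swap of $\tilde C_2$ and $u\tilde C_2$ fixes $\Gamma_1$, and so preserves $M^e$.

Conversely, let $D$ be a branch over a thin $M\subseteq\Gamma$, and let $v\in M^\perp$. Some $\Gamma_i$ contains $v$ and meets $D$. Otherwise, say, $v\in C_1$ and $D\subseteq C_2$; then $M\subseteq L$, and $M^\perp$ contains the non-adjacent vertices $u,v$. Pulling $\tilde D$ back to $E_i$ shows that $M$ arises from $\Gamma_i$. This proves regularity.

By Lemma 3.1(b), $\Theta A_{\Gamma_1}\Theta^{-1}\subseteq\mathcal W$. So the preimages of classes form an invariant partition into unions of parallel families. Equation (1) holds over each $M_1^e$ by the choice of weights, and hence over its translates. Apply Lemma 3.1(d). ∎

In particular, folds preserve saturation. A saturated weighted graph is *reduced* if it admits no fold.

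**Lemma 5.2.** Let $C\ne C'$ be equivalent branches over $L$ in a saturated weighted graph. Either they are branches at a common vertex, or they are singletons whose union is $L^\perp$.

*Proof.* If they are not branches at a common vertex, then $L^\perp\subseteq C\cup C'$. By equivalence $L^\perp$ meets both, so $L$ is free. By saturation one of them is a singleton, and then so is the other. ∎

**Proposition 5.3.** Let $\Gamma,\Delta$ be saturated and let $\phi:\Delta^e\to\Gamma^e$ be a weighted isomorphism.

(a) If both graphs are reduced, $\phi$ can be chosen with $\phi\Delta=\Gamma$.

(b) Suppose $\Gamma=R\sqcup C$ and $\Delta=R\sqcup C'$, where $C,C'$ are branches at $u\in R$. Suppose $\phi$ is trivial on $R$, $\phi\tilde C'=\tilde C$, and no fold deletes a proper subset of $C$ or $C'$. Then $\phi$ can be chosen with these properties and with $\phi\Delta=\Gamma$.

*Proof.* Among the permitted $\phi$, minimise $\sum_{v\in F}d(1,X_v)$, where $F=\phi\Delta$. Suppose $v\in F\setminus\Gamma$. Let $s^{\epsilon}$ be the first letter of the shortest element of $X_v$. Then $v$ lies in a branch $B$ at $s$ with $\epsilon h_s(B)>0$. This branch misses $\Gamma$, and applying $s^{-\epsilon}$ decreases $d(1,X_w)$ for all $w\in B$.

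Swapping $B$ with an equivalent branch that misses $F$ gives another permitted map. In case (b), this is because $B$ meets $\tilde C$ and misses $C$. So $\partial B$ meets $\tilde C$, and the swap fixes $R$ and a vertex of $\tilde C$.

By minimality, $s^{-\epsilon}B$ therefore meets $F$. By Lemma 2.1(d), $B$ and $s^{-\epsilon}B$ come from distinct equivalent branches of $\Delta$. In case (b), the first is a proper subset of $C'$. No fold deletes it, so Lemma 5.2 shows that $B=\{v\}$ and that $(\partial B)^\perp$ consists of infinitely many singleton branches over $\partial B$, exactly two of them in $F$.

One of these singletons is $\{s\}$, so $(\partial B)^\perp=((\operatorname{lk}s)^\perp)^e$. This set therefore has at least two vertices in $\Gamma$, and one of them is outside $F$. Swapping it with $v$ contradicts minimality.

Thus $F\subseteq\Gamma$. By symmetry $|\Gamma|\le|\Delta|$, so $F=\Gamma$. ∎

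Call $\phi$ *mixing at $L$* if, whenever $B$ is a branch over $L$ and $B'$ is equivalent to $\phi B$, some parallel of $B$ is mapped to a parallel of $B'$.

**Proposition 5.4.** If two saturated weighted graphs admit a weighted isomorphism of their extension graphs, they admit one that has finitely many scale values and is mixing at every separator.

*Proof.* Fold one of them to a reduced graph, with extension graph $E_0$. By Lemma 5.2, any two equivalent branches of $E_0$ are related by a weighted automorphism of scale 1 that is trivial on their boundary.

Let $\Gamma$ be either graph and let $\phi_0:E\to E_0$ be a weighted isomorphism. We use the doubling construction of [KK]. There are finite sets $\Gamma=F_0\subseteq F_1\subseteq\cdots$ exhausting $E$, with $F_{n+1}=F_n\cup g_nF_n$. Here $g_n$ is a power of some $u_n\in F_n$, and no branch at $u_n$ meets both $F_n$ and $g_nF_n$.

Explicitly, $F_n=\Omega_n\Gamma$ for a finite convex set $\Omega_n\subseteq A_\Gamma$. To include an edge labelled $u$ that leaves $\Omega_n$, adjoin $u^{\pm k}\Omega_n$ with $k=|h_u(\Omega_n)|$. The union is again convex.

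For each branch $B$ at $u_n$ meeting $F_n$, choose $a$ of scale 1, trivial on the boundary, that takes $\phi_nB$ to $\phi_ng_nB$. Put $\phi_{n+1}=a\phi_ng_n^{-1}$ on each such $g_nB$, and $\phi_{n+1}=\phi_n$ elsewhere. This is a weighted isomorphism by Lemma 3.1(c). It agrees with $\phi_n$ on $F_n$, and all its scales on $F_{n+1}$ already occur on $F_0$.

The preimage of a given vertex changes only when that vertex lies in one of the branches $\phi_ng_nB$. These miss $\phi_nF_n$ and meet $\phi_{n+1}F_{n+1}$. By Lemma 2.2(a) this happens finitely often. So the limit is surjective. It is a weighted isomorphism with finitely many scale values.

Let $\psi,\psi'$ be these limits for the two graphs. We take $\phi=\psi'^{-1}\alpha\psi$, where $\alpha$ is a limit of products of swaps of scale 1. At each stage $\alpha$ is frozen on a finite set, which we enlarge so as to exhaust its domain and range.

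Treat the pairs $(B,B')$ in turn. First freeze enough vertices to determine $\phi B$. Suppose it is equivalent to $B'$. Parallel families of branches are infinite, so one swap avoiding the frozen set makes a parallel of $B$ map to a parallel of $B'$. Freeze a vertex of it. The limit is mixing. ∎

## 6. Weighted isomorphisms give quasi-isometries

**Proposition 6.1.** If a weighted isomorphism $\phi:\Gamma^e\to\Delta^e$ has finitely many scale values and is mixing at every separator, then $A_\Gamma$ and $A_\Delta$ are quasi-isometric.

All constants in this section may depend on the weighted graphs and on this finite set of scales.

For parabolic $P$, let $X(P)$ be the cube complex spanned by a coset of $P$. The coordinates $(h_u)_{u\in P}$ embed it isometrically in $\ell^1(P)$, independently of the coset. Each maximal clique $\sigma$ of $P$ gives a flat in $X(P)$. On this flat, $h_u$ is arbitrary for $u\in\sigma$, and equals $h_u(\sigma\setminus\operatorname{St}u)$ otherwise. These flats cover $X(P)$.

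A *charted map* $\Phi$ is a weighted isomorphism $\phi$, with scales in our finite set, together with affine maps $f_u:\mathbb R\to\mathbb R$ of slope $1/\lambda_\phi(u)$. We regard $f_u$ as taking $h_u$-coordinates to $h_{\phi u}$-coordinates. Group elements act as charted maps of scale 1, so we can form translates $a\Phi b$.

If $P$ and $\phi P$ are parabolic, $\Phi$ sends the flat of $\sigma$ to the flat of $\phi\sigma$ by $\prod_{u\in\sigma}f_u$. This defines a multivalued map $\Phi_P:X(P)\to X(\phi P)$. For multivalued maps, quasi-isometry inequalities are required for all choices of values.

We call $\Phi$ *$\kappa$-aligned* at a separator $L$ if the following hold for $\Phi$, and likewise for $\Phi^{-1}$ at $\phi L$.

- $\Phi_{L^\perp}$ is a $(\kappa,\kappa)$-quasi-isometry.
- For each point component $Z$ over $L$, its values at $p(Z)$ lie within $\kappa$ of $p(\phi Z)$.

We will align $\Phi$ at all separators, from the largest to the smallest.

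**Lemma 6.2.** Let $L$ be a separator or the empty set. Let $Z$ be a component of $E\setminus L$ with $P=Z\cap L^\perp\neq\emptyset$. If $\Phi$ is $\kappa$-aligned at all separators properly containing $L$, then $\Phi_P$ is a quasi-isometry with constants depending only on $\kappa$.

*Proof.* The map is uniformly Lipschitz on each flat, and the hypotheses are invariant under translation and inversion. So it suffices to bound the diameter of $\Phi_P(1)$ when $L=L_0^e$, $Z=\tilde C$ and $P=Q^e$, with $Q=C\cap L_0^\perp$.

For a maximal clique $\sigma$ of $Q$, let $y_\sigma$ be the corresponding value at $1$. For $S\subseteq Q$ define the pseudometric
$$\delta_S(\sigma,\tau)=\sum_{u\in S^e}|h_{\phi u}(y_\sigma)-h_{\phi u}(y_\tau)|.$$
We bound $\delta_S$ by induction on $|S|$. Let $S\neq\emptyset$. Each $\sigma$ meets exactly one component of $\Gamma\setminus S^\perp$.

Suppose $\sigma,\tau$ meet the same component $D$. Let $u\in S^e$ lie in no $S'^e$ with $S'\subsetneq S$. Its neighbours in $\Gamma$ are exactly $S^\perp$. So either $D$ misses $\operatorname{St}u$, or $D=S=\{u\}$. In both cases the term of $u$ vanishes. Thus $\delta_S(\sigma,\tau)\le\sum_{S'\subsetneq S}\delta_{S'}(\sigma,\tau)$, which is bounded.

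Now fix $s\in S$, and suppose $\sigma$ meets a component $D$ not containing $s$. Then $D$ is a branch at $s$. Its boundary $M$ contains $L_0$, because $D$ meets $Q$. Also $M$ meets $C$, because $C$ is connected, meets $D$ and contains $s$. Hence $M\supsetneq L_0$ and $S\subseteq M^\perp\subseteq Q$.

Choose $\tau$ containing a maximal clique of $M^\perp$ through $s$. If $D$ misses $M^\perp$, put $\sigma'=\sigma$. Otherwise choose $\sigma'$ containing a maximal clique of $M^\perp$ in $D$. Consider the coordinates indexed by $\phi((M^\perp)^e)$. Those of $y_\tau$ form a value of $\Phi_{(M^\perp)^e}(1)$. Those of $y_{\sigma'}$ form either $p(\phi\tilde D)$ or another such value. Alignment at $M^e$ gives $\delta_S(\sigma',\tau)\le\kappa$.

So every clique is boundedly close to one meeting the component of $s$. This completes the induction. ∎

The next lemma is a relative form of the theorem of [PW]; compare [M].

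**Lemma 6.3.** Let $G$ and $G'$ each be a free product of finitely many, and at least two, nontrivial right-angled Artin groups. Call the cosets of these groups *factors*. Let $\mathcal P$ be a family of uniform quasi-isometries from factors of $G$ to factors of $G'$. Suppose it is invariant under translations on both sides, and every factor occurs as a domain or range. Then each $q_0\in\mathcal P$ lies in a subfamily that matches the factors bijectively and whose union is a quasi-isometry with uniform constants.

*Proof.* Translate so that the domain and range of $q_0$, the *roots*, contain $1$ and $q_0(1)=1$. Write $G=G_1*\dots*G_k$. Every other factor is $wG_j$ for a unique reduced word $w$ not ending in $G_j$. Call $w$ its *entry* and $j$ its *type*. Its *parent* is $wG_i$ if $w$ ends in $G_i$, and the root if $w=1$.

Choose $N$ so that a map in $\mathcal P$, or its coarse inverse, sends the entries of at most $N$ children to one point. In each $G_i$ mark two disjoint $N$-element sets $S_i,S_i'$ of nontrivial elements. Call a factor *reserved* if its entry ends in a marked syllable. By shifting along rays, choose an injection $\iota_i$ of bounded displacement from $G_i$ into its nontrivial unmarked elements.

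Let $V=wG_i$ and $y=wx\in V$. Put $w'=w\iota_i(x)$. Fix $j\ne i$ and a nontrivial unmarked $b\in G_j$, depending only on $i$. The *stock* of $(V,y)$ consists of the factors with entry in $w'S_j\cup w'bS_i'$. It contains at least $N$ reserved descendants of $V$ of each type, all with entries near $y$. At most two factors lie between $V$ and each of them, and those are unreserved. Distinct stocks are disjoint. Do the same in $G'$.

Starting with the roots, process the matched pairs $q_V:V\to V'$ in a queue. Match each unmatched child of $V$, with entry $e$, to its own factor of suitable type in the stock of $(V',q_Ve)$. Use a map in $\mathcal P$ taking entry to entry. Treat the unmatched children of $V'$ symmetrically. These stocks are still unused, since an unreserved factor is matched only when its parent is processed. Every factor is eventually matched.

It remains to check that the maps on a factor and on its parent nearly agree at its entry. This is immediate for a factor matched as a child, and so for every unreserved factor. For a factor taken from a stock, it follows by the triangle inequality through the intervening factors. The union is therefore coarsely Lipschitz, and so is its inverse. ∎

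A *piece* of $\Phi$ at $L$ is the restriction to a full component of $a\Phi b$, where $b\in\langle L^\perp\rangle$ and $a\in\langle\phi L^\perp\rangle$. A *modification at $L$* replaces $\Phi$ on the full components by pieces that match them bijectively with the full components over $\phi L$. The result is a charted map by Lemma 3.1(c).

**Lemma 6.4.** Suppose $\Phi$ is mixing at $L$ and $\kappa$-aligned at all separators properly containing $L$. Let $Z_0$ be full over $L$. Then some modification at $L$ is unchanged on $Z_0$ and is $\kappa'$-aligned at $L$, where $\kappa'$ depends only on $\kappa$.

*Proof.* By Lemma 2.1(c), the factor components correspond to the factors of a free product decomposition of $X(L^\perp)$. By Lemma 6.2, their pieces give uniform quasi-isometries. If $L$ is not free, keep $\Phi$ on the unique factor component. If $L$ is free, use Lemma 6.3, starting with $\Phi|_{Z_0}$ if $Z_0$ is a factor component. In both cases we obtain a uniform quasi-isometry $q:X(L^\perp)\to X(\phi L^\perp)$.

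Let $U$ be a class of point components. By mixing, any member of $U$ can be sent to any member of $\phi U$ by a piece. So we need a bijection $\beta:U\to\phi U$ with $p(\beta Z)$ uniformly near $q(p(Z))$.

If $L$ is not thin, both spaces are non-amenable. Neighbourhoods of a uniform radius then expand finite sets by any prescribed factor. Hall's marriage theorem gives $\beta$, as in [W].

If $L$ is thin, $q$ is affine with determinant $1/\lambda_\phi(L^\perp)$. Assign to $Z\in U$ the $q$-image of the unit cube at $p(Z)$. Assign to $Z'\in\phi U$ the unit cube at $p(Z')$. **In this section the weights of $\Gamma$ and $\Delta$ are taken to be 1**, which is the case needed for Theorem A. So $m(U)$ counts the members of $U$ at each lattice point. By (1), the matrix of overlap volumes has all row and column sums equal to $m(U)$. Hall's theorem gives a bijection between overlapping boxes.

Finally, suppose $Z_0$ is a point component. After interchanging two values of $\beta$ with the same position, we may assume $\beta Z_0=a\phi Z_0$ for some $a\in\langle\phi L^\perp\rangle$. Use the piece $a\Phi$ on $Z_0$, and then compose all pieces with $a^{-1}$. ∎

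*Proof of Proposition 6.1 (all weights being 1).* Choose any maps $f_u$ with the required slopes. The *germ* of $\Phi$ at $L$ is its restriction to $L^\perp$, together with the induced bijection of full components. Alignment depends only on the germ, and mixing only on the bijection.

A modification at $L_1$ affects other separators $L$ as follows.

- If $L\not\subseteq L_1$, then by Locality the new germ at $L$ is a translate of the old germ at a translate of $L$. It is unchanged if some vertex of $L\setminus L_1$ lies in an unmodified component.
- If $L\subsetneq L_1$, the bijection is unchanged. Indeed, each full component over $L$ either meets $L_1$ or is a non-full component of $E\setminus L_1$.

The *level* of $L$ is the greatest length of a strictly increasing chain of separators starting at $L$. Levels are bounded and are preserved by isomorphisms. Assume inductively that $\Phi$ is $\kappa$-aligned at all levels below $\ell$ and mixing at all other levels. By the two observations, applying Lemma 6.4 at level $\ell$ preserves these three properties:

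- $\kappa$-alignment below level $\ell$;
- mixing above level $\ell$;
- at each separator of level $\ell$, either mixing or $\kappa'$-alignment.

Say that $L$ *splits* a finite set $F$ if $F$ meets two full components over $L$. Suppose $\Phi$ is $\kappa'$-aligned at all level-$\ell$ separators splitting $F$, and let $w$ be a vertex. By Lemma 2.2(b), finitely many level-$\ell$ separators $L_1,\dots,L_n$ split $F\cup\{w\}$ but not $F$.

Let $Z_i$ be the unique full component over $L_i$ meeting $F$. Number them so that $Z_i\subsetneq Z_j$ implies $i<j$. Align at $L_1,\dots,L_n$ in turn, where necessary, keeping $Z_i$ unchanged at step $i$. This does not change $\Phi$ on $F$.

Suppose step $i$ changes the germ at some $L\not\subseteq L_i$. Then $L$ misses $Z_i$, and some $x\in L$ lies in a full component over $L_i$ that misses $F$. Let $Z$ be full over $L$ and meet $F$. Since $Z\cup\{x\}$ is connected, $Z$ meets $L_i$. Hence $Z\supsetneq Z_i$. It follows that $L$ does not split $F$ and is not an earlier $L_j$.

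So $\Phi$ is now aligned at all level-$\ell$ separators splitting $F\cup\{w\}$. The same procedure for $\Phi^{-1}$ adds any vertex to $\phi F$. Alternate the two procedures so as to exhaust both graphs. Every separator eventually splits $F$. From then on its bijection is constant, and so is its germ if its level is at most $\ell$. The limit is therefore uniformly aligned through level $\ell$ and mixing above it.

After finitely many levels, $\Phi$ is uniformly aligned everywhere. If $E$ is connected, Lemma 6.2 with $L=\emptyset$ shows that $\Phi_E$ is a quasi-isometry. Otherwise $\emptyset$ is a separator, and alignment there gives the same conclusion. ∎

## 7. Deciding equivalence

Keep the notation from the start of §5. The following converse to folding reduces equivalence to a question about smaller graphs.

**Proposition 7.1.** Let $(C_1,C_2)$ be regular. Suppose a weighted isomorphism $\psi:E_2\to E_1$ is trivial on $R\cup\operatorname{St}u$ and takes the branch of $C_2$ to the branch of $C_1$. Then $C_1$ and $C_2$ are equivalent in $\Gamma$.

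*Proof.* **Step 1: limbs.** Call the components of $E_i\setminus R^e$ *limbs*. Two limbs, from either graph, are *similar* if they have the same boundary and a weighted isomorphism trivial on it takes one to the other.

By Lemma 2.1(b), a limb $Z$ of $E_i$ is, after translation by $A_R$, a branch at $u$ with boundary $M^e\subseteq L^e$. Either $Z=\tilde C_i$, or $C_i$ meets $M^\perp$. The sets $u^kZ$ are similar limbs of distinct heights.

Every similarity class occurs in both graphs. By symmetry, let $Z\subseteq E_2$; the case $Z=\tilde C_2$ is given. Otherwise, applying $\psi$ shows that $\tilde C_1$ contains a vertex $s\in(M^e)^\perp$. Some $u^k\psi Z$ misses $s$, and so is a branch at $s$. Since $s\notin R^e$, (H) shows that some $s^ju^k\psi Z$ misses $R^e$. This is a limb similar to $Z$.

**Step 2: absorbing one vertex of a tree.** Consider the Bass–Serre tree of $A_{\Gamma_1}*_{A_R}A_{\Gamma_2}$. It presents $E$ as a tree of *vertex graphs* $gE_i$, glued along the graphs $gR^e$. Exhaust it by finite subtrees $T_n$, adding one edge at a time. Start with the vertex of $E_1$, and add the edge of $R^e$ first. Let $Y_n$ be the union of the vertex graphs of $T_n$. By the Helly property, adjacent vertices of $Y_n$ lie in one of these graphs.

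Translate the edge added to $T_n$ so that it is the edge of $R^e$, with old end $E_i$. The other vertex graphs of $T_n$ meet $E_i$ within finitely many other edge graphs $gR^e$. For $a\in A_R$, none of these contains $au$, because $X_{au}\subseteq A_R$. By (H), each meets the branches at $au$ in at most one height.

So each similarity class contains infinitely many limbs of $E_i$ that miss all other vertex graphs of $T_n$ and any prescribed finite set. Call these limbs *spare*. Map the spare limbs and the limbs of the new vertex graph bijectively onto the spare limbs, using similarities. Extend by the identity. This gives a scaled graph isomorphism $\theta_n:Y_{n+1}\to Y_n$, trivial on the prescribed finite set.

**Step 3: control of weights.** Call a scaled induced embedding $\theta$ between weighted extension graphs *faithful* if, for each thin separator $P$, there is $\gamma\in\mathcal W$ such that:

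- $\gamma$ agrees with $\theta$ on $P^\perp$;
- $\theta$ maps each branch $B$ over $P$ into a branch equivalent to $\gamma B$.

Faithful maps compose. We claim that $\theta_n:E_j\to E_i$ is faithful for $j=1,2$. If $P$ meets a limb, take for $\gamma$ the map used on that limb, and argue as in Locality.

Otherwise, after translating by $A_R$, we have $P=M^e$ with $M\subseteq R$. Also $M^\perp\subseteq R$, since otherwise $M^\perp$ would contain both $u$ and a vertex of $C_j$. Take $\gamma$ to be whichever of $1,\psi,\psi^{-1}$ maps $E_j$ to $E_i$.

Consider a branch $k\tilde D$ with $k\in A_{M^\perp}$. If $D$ meets $R$, then $\theta_n$ maps it into $k\gamma\tilde D$, because $\theta_n$ fixes $R^e$. Otherwise $D=C_j$, and $\theta_n$ maps it to a similar limb. In both cases the target branch is equivalent to $\gamma(k\tilde D)$. This proves the claim. On all other vertex graphs, $\theta_n$ is the identity.

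**Step 4: the limit.** Choose the prescribed finite sets back and forth, so that the maps $\theta_0\theta_1\cdots\theta_n$ converge to a scaled isomorphism $\Theta:E\to E_1$. We may arrange that $\Theta$ fixes $\Gamma_1$ and agrees with $\theta_0$ on $C_2$. Then $\Theta\tilde C_1$ and $\Theta\tilde C_2$ are equivalent. Each separator has only finitely many classes, so faithfulness passes to the limit. Thus $\Theta g|_{E_i}$ is faithful for all $g\in A_\Gamma$.

We verify Lemma 3.1(d). Let $M\ne L$ be thin in $\Gamma$. By regularity, the branches over $M^e$ correspond, with their weights, to those over some $M_i^e$ in $E_i$. By faithfulness, $\Theta g$ pulls classes back to the classes of $E_i$, independently of $g$, and satisfies (1).

If $L$ is thin, apply faithfulness on both $E_1$ and $E_2$. This gives two formulas for the weight of a class over $\Theta gL^e$. The branches in $R$ contribute equally to both. So the preimage of the class contains the family of $C_1$ exactly when it contains the family of $C_2$. Again the partition is independent of $g$ and satisfies (1).

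Hence $\Theta\in\mathcal W$, and $C_1,C_2$ are equivalent. ∎

**Proposition 7.2.** Equivalence of branches in a saturated weighted graph is decidable.

*Proof.* We use recursion on the number of vertices. Let $C_1\neq C_2$ have the same boundary. If they are not branches at a common vertex, they are equivalent exactly when both are singletons, by Lemma 5.2. Otherwise proceed as follows.

1. Answer no unless the pair is regular and both $\Gamma_i$ are saturated.
2. In each $\Gamma_i$, perform folds deleting proper subsets of what remains of $C_i$, for as long as possible. By Proposition 5.1, the remainder is still a branch at $u$.
3. Answer yes exactly when the two resulting finite graphs admit an isomorphism with scales, trivial on $R$, that maps classes of thin branches onto classes and satisfies (1).

Steps 2 and 3 need equivalence only in smaller graphs. In Step 3 there are finitely many graph isomorphisms to try. For each, the logarithms of the scales must solve a system $Ax=(\log r_j)_j$, with $A$ integral and the $r_j$ positive rationals. This is solvable exactly when $\prod_j r_j^{n_j}=1$ for every vector $n$ in an integral basis of the left kernel of $A$. That is decidable.

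If the answer is yes, the isomorphism extends equivariantly to a weighted isomorphism, by Lemma 3.1(a). Composing with the maps of Proposition 5.1 gives the hypothesis of Proposition 7.1.

Conversely, suppose $C_1,C_2$ are equivalent. By Proposition 5.1, Step 1 is passed. The maps of that proposition, together with a swap, give the hypothesis of Proposition 5.3(b) for the graphs produced in Step 2. So the answer is yes. ∎

## 8. Proofs of the theorems

**Theorem A.** Cores are computable by Lemma 2.3 and Proposition 7.2. By Lemma 2.3 we may assume that $\Gamma$ and $\Delta$ are saturated, with all weights 1.

By Propositions 4.1, 5.4 and 6.1, the groups are quasi-isometric exactly when there is a weighted isomorphism $\Gamma^e\to\Delta^e$. By Proposition 5.1, this holds exactly when there is one $\Gamma_0^e\to\Delta_0^e$.

By Proposition 5.3(a), such a map can be chosen to take $\Gamma_0$ onto $\Delta_0$. By Lemma 5.2, distinct thin branches of a core are inequivalent, so (1) becomes $(*)$. Conversely, $(*)$ gives a weighted isomorphism, as noted after Lemma 3.1. Finally, $(*)$ is decidable by the linear algebra in Proposition 7.2. ∎

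**Theorem B.** By Lemma 2.3 and Proposition 4.1, there are induced embeddings
$$\Gamma\subseteq\hat\Gamma^e\cong\hat\Delta^e\hookrightarrow\Delta^e,$$
and symmetrically. The group embeddings follow from [KK]. ∎

**Theorem C.** Build $\Gamma(n)$ as follows. Take a triangle $u_1,u_2,u_3$ and two non-adjacent vertices $a,b$, each joined to all the $u_i$. For each $i$, add $n$ paths $a,c,d,b$ whose new vertices $c,d$ are also joined to $u_i$.

The branches at $u_i$ are the edges $\{c,d\}$ attached to $u_j$ for $j\neq i$. Such a branch has boundary $\{a,b,u_j\}$, and $\{a,b,u_j\}^\perp$ consists of the other two triangle vertices. At every other vertex $x$ there is one branch $C$, and $(\partial C)^\perp=\{x\}$. So all separators are thin. Hence $\Gamma(n)$ is saturated and has weak type II.

Fold the duplicate paths of $\Gamma(2)$. The result is $\Gamma(1)$ with weight 2 on the three edges $\{c,d\}$. The scales $\lambda_{u_i}=\sqrt2$, with all other scales 1, satisfy $(*)$. So $A_{\Gamma(1)}$ and $A_{\Gamma(2)}$ are quasi-isometric.

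Suppose some quasi-isometry $A_{\Gamma(1)}\to A_{\Gamma(2)}$ came from an isomorphism of finite-index subgroups. Since $P_{u_i}=\{u_i\}$, it would take a power of $u_i$ to a power of $\phi u_i$. The numbers $\mu_{u_i}$ of §4 would then be rational. But (2) gives $\mu_{u_i}\mu_{u_j}=2$ for all $i\ne j$, so $\mu_{u_i}=\sqrt2$. ∎
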